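\documentclass[aps,pra,onecolumn,notitlepage]{revtex4-1}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{braket}
\usepackage{hyperref}

\allowdisplaybreaks[1]

\DeclareMathOperator{\per}{Per}
\DeclareMathOperator{\trace}{Tr}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\poly}{Poly}
\DeclareMathOperator{\mean}{\mathbb{E}}
\newcommand{\tv}{d_{\mathrm{TV}}}

\begin{document}
\title{Classically simulating lossy and partially-distinguishable boson sampling on every interferometer beyond the square-root limit}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Boson Sampling becomes classically easy once enough photons are lost, but how much loss is known to be enough depends on the interferometer.
For a Haar-random interferometer, any constant loss rate has recently been shown to suffice.
For an arbitrary interferometer, efficient simulation has been limited to about $\sqrt n$ surviving photons out of $n$.
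We give a sampler which places photons one at a time, replacing each conditional probability by a low-degree polynomial fitted to exactly computable moments.
For every interferometer it reaches inverse-polynomial total variation error in polynomial time when at most $n^{1-\delta}$ photons survive on average, for any fixed $\delta>0$.
It does so in quasi-polynomial time when up to a small constant times $n/\log^2 n$ photons survive.
The same bounds hold under non-uniform loss and for photons in arbitrary internal states, and they improve under uniform partial distinguishability.
The proof rests on a Poincar\'e inequality for lossy photon counts, which remains valid after conditioning on a few detected photons.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Sampling problems offer a way to demonstrate a quantum speedup without building a universal quantum computer.
In Boson Sampling, $n$ single photons pass through an $m$-mode linear optical interferometer and are counted at its output.
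Aaronson and Arkhipov gave evidence that no efficient classical algorithm can reproduce the resulting distribution~\cite{aaronson2013}, and the standard classical samplers for the ideal problem take time exponential in $n$~\cite{neville2017,clifford2018}.

Real photons are lost, and are never perfectly indistinguishable.
Renema \textit{et al.}\ showed that both effects suppress high-order interference in a random interferometer~\cite{renema2018,renema2018loss}.
For loss, this line of work has recently led to polynomial-time samplers at every fixed transmission $\eta<1$~\cite{go2026,lim2026,angrisani2026}.
Those guarantees hold for most Haar-random interferometers.
They need not hold for a given device, and in particular not for one with a structured design.

Much less is known if the guarantee has to cover \emph{every} interferometer.
Moylett, Garc\'{i}a-Patr\'{o}n, Renema and Turner gave such a guarantee for transmission $\eta$ and pairwise photon overlap $x$, with a runtime exponential in $n\eta x$~\cite{moylett2019}.
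Polynomial-time samplers are known when about $\sqrt n$ photons survive~\cite{oszmaniec2018,garciapatron2019,park2025}.
To our knowledge this limit has not been passed for single-photon inputs, although Lim has reached the exponent $2/3$ for squeezed inputs~\cite{lim2026gbs}.

Here we show that the exponent can be taken arbitrarily close to one.
For each integer $k\geq1$ we give a classical sampler which uses $m^{O(k)}$ arithmetic operations, and whose total variation distance from the true output distribution, collisions included, satisfies
\begin{equation}
\tv\leq n^2\left(1400\,k^2\xi\right)^{k/2},\qquad \xi=\frac{\eta x}{1-\eta+\eta x}\leq\eta,
\label{eqn:main}
\end{equation}
for every interferometer.
Inverse-polynomial error therefore takes polynomial time if $\xi\leq n^{-\delta}$ for any fixed $\delta>0$, and quasi-polynomial time if $\xi$ is below a small constant times $1/\log^2n$.
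The improvement is asymptotic, and it does not extend to constant $\xi$.

The samplers of Refs.~\cite{go2026,lim2026,angrisani2026} approximate the whole output distribution by a low-degree correction to a simple reference distribution, which requires the output to be well spread out.
Our sampler approximates only the conditional distribution of the next photon, and the error is measured under the true distribution of the earlier photons.
No reference distribution is needed.

Section~\ref{sec:background} describes loss in first quantization and reviews earlier simulations.
Section~\ref{sec:expansion} presents the sampler.
We prove a Poincar\'e inequality in Sec.~\ref{sec:poincare}, and use it in Sec.~\ref{sec:worst-case} to bound the worst-case error for a fixed number of surviving photons.
Section~\ref{sec:distinguishability} adds distinguishability and completes the proof of Eq.~(\ref{eqn:main}), which Sec.~\ref{sec:comparison} compares with earlier bounds.
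Section~\ref{sec:non-uniform} treats non-uniform imperfections, and Sec.~\ref{sec:conclusion} lists what remains open.

\section{Preliminaries}
\label{sec:background}

\subsection{Photon loss in first quantization}
\label{sec:first-quantization}

Let $U$ be an $m\times m$ unitary with $m\geq\max(n,2)$, and let one photon enter each of its first $n$ modes.
For a Fock vector $s=(s_1,\dots,s_m)$ we write $|s|=\sum_js_j$ and $s!=\prod_js_j!$, and $e_j$ denotes a single photon in mode $j$.
The total variation distance is $\tv(P,Q)=\frac12\sum_s|P(s)-Q(s)|=\sum_s(P(s)-Q(s))_+$, where $y_+=\max(y,0)$.

It is convenient to record which sources have supplied a photon in a register of $n$ qubits.
Its basis states are $\ket{I}$ for $I\subseteq[n]$, and we say that a superposition of states with $|I|=r$ has \emph{weight} $r$.
Let $\sigma_i=\ket{1}\bra{0}$ act on qubit $i$, let $\sigma_I=\prod_{i\in I}\sigma_i$, and define the commuting operators
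\begin{equation}
E_j=\sum_{i=1}^nU_{ji}\sigma_i,\qquad E^s=\prod_{j=1}^mE_j^{s_j}.
\end{equation}
Since $\sigma_i^2=0$, we have
\begin{equation}
E^s\ket{\emptyset}=\sum_{|I|=|s|}\per(U_{s,I})\ket{I},
\label{eqn:permanent}
\end{equation}
where $U_{s,I}$ takes the columns of $U$ in $I$ and repeats row $j$ a total of $s_j$ times.
Unitarity gives $\sum_jE_j^\dagger E_j=\sum_i\sigma_i^\dagger\sigma_i$.
From this and the Cauchy--Schwarz inequality, a unit vector $\phi$ of weight $r$ satisfies
\begin{equation}
\sum_j\|E_j\phi\|^2=n-r,\qquad \|E_j\phi\|^2\leq(n-r)\nu_j,
\label{eqn:sum-rule}
\end{equation}
where $\nu_j=\sum_{i=1}^n|U_{ji}|^2$ and $\sum_j\nu_j=n$.

For $0\leq t\leq n$, define
\begin{equation}
p_t(j_1,\dots,j_t)=\frac{(n-t)!}{n!}\,\big\|E_{j_1}\cdots E_{j_t}\ket{\emptyset}\big\|^2.
\label{eqn:marginal}
\end{equation}
By Eq.~(\ref{eqn:sum-rule}), $p_n$ is a permutation-invariant distribution on lists of $n$ output modes, and $p_t$ is its marginal on any $t$ entries.
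These are the marginals used by Clifford and Clifford~\cite{clifford2018}.
By Eq.~(\ref{eqn:permanent}), $t$ entries have Fock vector $s$ with probability $\binom nt^{-1}\sum_{|I|=t}|\per(U_{s,I})|^2/s!$.
This is the output distribution when a uniformly random set of $t$ photons survives.
Uniform loss thus amounts to drawing a list from $p_n$ and keeping each entry independently with probability $\eta$.
If some entries have Fock vector $s$, any further entry equals $j$ with probability
\begin{equation}
\pi(j|s)=\frac{\|E_jE^s\ket{\emptyset}\|^2}{(n-|s|)\,\|E^s\ket{\emptyset}\|^2}.
\label{eqn:conditional}
\end{equation}

The same calculation applies with any unit vector $\phi$ of weight $r$ in place of $\ket{\emptyset}$.
For a transmission $\gamma$ it gives the probability distribution
\begin{equation}
P_\phi(s)=\|K_s\phi\|^2,\qquad K_s\phi=\sqrt{\frac{\gamma^{|s|}(1-\gamma)^{n-r-|s|}}{s!}}\;E^s\phi .
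\label{eqn:pinned}
\end{equation}
In particular, suppose we condition on $r$ specified entries having Fock vector $u$, and keep each of the other $n-r$ entries with probability $\gamma$.
The Fock vector of these kept entries then has distribution $P_\phi$ with $\phi\propto E^u\ket{\emptyset}$.
We call this the distribution \emph{pinned} at $u$.

\subsection{Classical simulation for every interferometer}
\label{sec:worst-review}

Suppose the internal states of the photons have Gram matrix $\mathcal S_{ii'}=x+(1-x)\delta_{ii'}$, with $x\in[0,1]$.
Moylett \textit{et al.}~\cite{moylett2019} showed that under uniform loss the output is exactly a mixture in which each photon, independently of the others, is
\begin{equation}
\begin{cases}
\text{lost}&\text{with probability }1-\eta,\\
\text{kept and fully distinguishable}&\text{with probability }\eta(1-x),\\
\text{kept and fully indistinguishable}&\text{with probability }\eta x.
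\end{cases}
\label{eqn:mixture}
\end{equation}
The binomial form of this model of distinguishability was found independently by Shchesnovich~\cite{shchesnovich2019}.
The \emph{state truncation} algorithm of Ref.~\cite{moylett2019} allows at most $k$ indistinguishable photons and simulates them exactly.
It takes time $O(k2^k+\poly(m))$, and its error is bounded by $\Pr[\mathrm{Bin}(n,\eta x)>k]$, so $k$ must be at least about $n\eta x$.

A second approach replaces the lossy input by a particle-separable state~\cite{oszmaniec2018} or a thermal state~\cite{garciapatron2019}.
This achieves error $\epsilon$ in polynomial time if $\eta=O(\sqrt{\epsilon/n})$.
Matrix product state methods reach essentially the same scale~\cite{park2025}.
Constant transmission can be handled for constant-depth circuits, below a threshold which depends on the architecture~\cite{oh2025}.

\subsection{Classical simulation for random interferometers}

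Go and Jeong~\cite{go2026} gave a sampler which runs in time $\poly(m,1/\epsilon)$ at any fixed $\eta<1$, for Haar-random $U$ with many more modes than photons.
Lim~\cite{lim2026} and Angrisani and Mhiri~\cite{angrisani2026} obtained such samplers with no restriction on the number of modes.
The latter authors also gave a quasi-polynomial sampler for any $U$ whose ideal output has polynomially bounded $\chi^2$ divergence from the uniform distribution.
For a general interferometer this divergence can be exponentially large.

\section{Expanding in terms of conditional probabilities}
\label{sec:expansion}

Until Sec.~\ref{sec:distinguishability} we take the photons to be indistinguishable, and suppose that a uniformly random set of exactly $N$ of them survives.
The task is then to sample from $p_N$.

State truncation begins by choosing \emph{which} photons survive, and is left with an ideal Boson Sampling problem.
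We leave that choice unmade and work with $\pi(j|s)$, in which it has been averaged out.
We shall see that when $N$ is small compared with $n$, this function is close to a low-degree polynomial in $s_1,\dots,s_m$.

\subsection{Fitting the conditional probabilities}

Let $\mean_t$ denote the expectation over the Fock vector $s$ of a list drawn from $p_t$.
For each $t<N$ and $j\in[m]$, let $q_{t,j}$ be a real polynomial of degree less than $k$ which minimises
\begin{equation}
\mean_t\left[\big(\pi(j|s)-q_{t,j}(s)\big)^2\right].
\label{eqn:fit}
\end{equation}
Such a least-squares approximation to a conditional expectation is determined by moments (see, e.g., Ref.~\cite{alghamdi2021}).
Here its coefficients solve a linear system, the normal equations, whose matrix and right-hand side have entries
\begin{align}
\mean_t[s_{v_1}\cdots s_{v_r}]&=\sum_{\ell_1,\dots,\ell_r\in[t]}\Pr[j_{\ell_1}=v_1,\dots,j_{\ell_r}=v_r],&&r\leq2k-2,\\
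\mean_t[\pi(j|s)\,s_{v_1}\cdots s_{v_r}]&=\sum_{\ell_1,\dots,\ell_r\in[t]}\Pr[j_{t+1}=j,\ j_{\ell_1}=v_1,\dots,j_{\ell_r}=v_r],&&r\leq k-1.
\end{align}
Each probability is either zero or a marginal (\ref{eqn:marginal}) on fewer than $2k$ entries.
By Eq.~(\ref{eqn:permanent}), it can be computed from at most $n^{2k}$ permanents of size below $2k$.
There are at most $(m+1)^{k-1}$ unknown coefficients, so all the $q_{t,j}$ can be found in $m^{O(k)}$ arithmetic operations.

The normal equations always have a solution, and any solution will do.
If $U$ has rational real and imaginary parts they can be solved exactly, with an overhead polynomial in the bit length and the size of the system.
Their conditioning therefore plays no role.

\subsection{Classical simulation}

The sampler starts from $s=0$.
For $t=0,\dots,N-1$, it draws a mode $j$ with probability
\begin{equation}
\hat\pi(j|s)=\frac{q_{t,j}(s)_+}{\sum_{j'}q_{t,j'}(s)_+}
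\label{eqn:sampler}
\end{equation}
and replaces $s$ by $s+e_j$.
If the denominator vanishes, it draws $j$ uniformly.
The output is the final $s$, and the total cost is $m^{O(k)}$.

Sampling photon by photon is due to Clifford and Clifford~\cite{clifford2018}, and chain rules built on low-order approximations have been used before~\cite{renema2020,dodd2025}.
Our contribution is the error bound for the choice (\ref{eqn:fit}).
In the next two sections we prove that, for every $U$,
\begin{equation}
\tv\leq n^2\left(\frac{500\,k^2N}{n}\right)^{k/2}.
\label{eqn:fixed-number}
\end{equation}

The sampler is also exact whenever $N\leq k$.
To see this, let
\begin{equation}
C_u(s)=\prod_j\binom{s_j}{u_j},
\label{eqn:binomial-basis}
\end{equation}
which is a polynomial of degree $|u|$.
On Fock vectors with $|s|=|u|$ it is the indicator of $s=u$.
Hence for $t<k$ the minimum of Eq.~(\ref{eqn:fit}) is zero.

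\section{A Poincar\'e inequality for pinned photons}
\label{sec:poincare}

Let $0<\gamma\leq1/2$, and let $\phi$ be a unit vector of weight $r$ with $r\gamma\leq1/25$.
In this section we show that every real function $g$ of the photon counts satisfies
\begin{equation}
\var_{P_\phi}[g]\leq4\,\mathcal D(g),\qquad
\mathcal D(g)=\sum_sP_\phi(s)\sum_js_j\big(g(s)-g(s-e_j)\big)^2 .
\label{eqn:poincare}
\end{equation}
In words, a function which changes little when a photon is removed must be nearly constant.
The constant $4$ does not depend on $U$, $n$ or $m$.
We purify $P_\phi$, split the variance into two orthogonal parts, and bound each in turn.

\subsection{The purification is a gapped ground state}

Let $a_j$ annihilate a photon in output mode $j$, and define the input modes by $b_i^\dagger=\sum_jU_{ji}a_j^\dagger$.
For $i\leq n$, let $J_i$ be the isometry from qubit $i$ to input mode $i$ and qubit $i$ given by
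\begin{equation}
J_i\ket0=\sqrt{1-\gamma}\ket{0,0}+\sqrt\gamma\ket{1,1},\qquad J_i\ket1=\ket{0,1},
\label{eqn:local-isometry}
\end{equation}
where the first label is the photon number.
Let $J$ be the tensor product of these maps, with vacuum in the remaining input modes, and put $\lambda=\gamma/(1-\gamma)\leq1$.
Since $\sum_{i\leq n}b_i^\dagger\sigma_i=\sum_ja_j^\dagger E_j$, we have
\begin{equation}
J\phi=(1-\gamma)^{(n-r)/2}\exp\Big(\sqrt\lambda\sum_{i\leq n}b_i^\dagger\sigma_i\Big)\ket{\mathrm{vac}}\otimes\phi=\sum_s\ket s\otimes K_s\phi,
\label{eqn:purification}
\end{equation}
where $\ket s$ is an output Fock state.
Counting the photons of $J\phi$ therefore gives $P_\phi$.

Now define
\begin{equation}
H=\sum_jc_j^\dagger c_j,\qquad c_j=a_j-\sqrt\lambda E_j .
\end{equation}
We can write $c_j=\sum_iU_{ji}d_i$, where $d_i=b_i-\sqrt\lambda\sigma_i$ for $i\leq n$ and $d_i=b_i$ for $i>n$.
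By unitarity $H=\sum_id_i^\dagger d_i$, and these terms act on different tensor factors.

For $i>n$ the term is a number operator.
For $i\leq n$ it annihilates $\ket{0,1}$, and for each $p\geq0$ it acts on the span of $\ket{p,0}$ and $\ket{p+1,1}$ as
\begin{equation}
\begin{pmatrix}p+\lambda&-\sqrt{\lambda(p+1)}\\-\sqrt{\lambda(p+1)}&p+1\end{pmatrix}.
\end{equation}
For $p=0$ the eigenvalues are $0$, with eigenvector $J_i\ket0$, and $1+\lambda$.
For $p\geq1$ the smaller eigenvalue is at least the determinant divided by the trace, which is $p(p+1)/(2p+1+\lambda)\geq1/2$.
The kernel of $H$ is therefore the range of $J$, and
\begin{equation}
H\geq\tfrac12\left(1-JJ^\dagger\right).
\label{eqn:gap}
\end{equation}

Assume from now on that $g$ has mean zero under $P_\phi$, and let $G=\sum_sg(s)\ket s\bra s$.
Then $\var[g]=\|GJ\phi\|^2$.
As $c_jJ=0$ and $G$ commutes with $E_j$, we have $c_jGJ\phi=[a_j,G]J\phi$.
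Moreover $[a_j,G]\ket s=\sqrt{s_j}\,(g(s)-g(s-e_j))\ket{s-e_j}$, so that $\sum_j\|c_jGJ\phi\|^2=\mathcal D(g)$.
Equation~(\ref{eqn:gap}) then gives
\begin{equation}
\var[g]=\|(1-JJ^\dagger)GJ\phi\|^2+\|J^\dagger GJ\phi\|^2\leq2\,\mathcal D(g)+\|J^\dagger GJ\phi\|^2 .
\label{eqn:split}
\end{equation}
It remains to show that the last term is at most $\var[g]/2$.

\subsection{Low-weight states give similar distributions}

We first show that any two unit vectors $\psi,\psi'$ of weight $r$ satisfy
\begin{equation}
\tv(P_\psi,P_{\psi'})\leq\tfrac14 .
\label{eqn:close}
\end{equation}
Write $\psi=\sum_{|I|=r}\psi_I\ket I=R\ket\emptyset$, with $R=\sum_I\psi_I\sigma_I$, and let $\omega_s=K_s\ket\emptyset\bra\emptyset K_s^\dagger$.
Since $R$ commutes with every $E_j$,
\begin{equation}
P_\emptyset(s)=\trace[\omega_s],\qquad(1-\gamma)^rP_\psi(s)=\trace[\omega_sR^\dagger R].
\label{eqn:reweight}
\end{equation}
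By Eqs.~(\ref{eqn:local-isometry}) and (\ref{eqn:purification}), $\mu=\sum_s\omega_s$ is the product state $\big((1-\gamma)\ket0\bra0+\gamma\ket1\bra1\big)^{\otimes n}$.

Let $Z_i=\ket0\bra0-\ket1\bra1$ and $Z_X=\prod_{i\in X}Z_i$.
Applying $\sigma_i^\dagger\sigma_i=\sigma_i\sigma_i^\dagger+Z_i$ to each qubit in $I\cap I'$ gives $\sigma_I^\dagger\sigma_{I'}=\sum_{X\subseteq I\cap I'}Z_X\sigma_{I'\setminus X}\sigma_{I\setminus X}^\dagger$.
Therefore
\begin{equation}
R^\dagger R=\sum_{|X|\leq r}Z_XR_XR_X^\dagger,\qquad R_X=\sum_{I\supseteq X}\psi_I\sigma_{I\setminus X}.
\end{equation}
The operators $Z_X$ and $R_X$ act on disjoint qubits, so $Z_XR_XR_X^\dagger\geq-R_XR_X^\dagger$.
When $|X|=r$, $R_X$ is the scalar $\psi_X$.
It follows that $R^\dagger R\geq1-W$, where
\begin{equation}
W=\sum_{|X|=r}|\psi_X|^2(1-Z_X)+\sum_{|X|<r}R_XR_X^\dagger\geq0 .
\end{equation}
Equation~(\ref{eqn:reweight}) now gives $P_\emptyset(s)-P_\psi(s)\leq\trace[\omega_sW]$.
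The right-hand side is non-negative, so $\tv(P_\emptyset,P_\psi)\leq\trace[\mu W]$.

We have $\trace[\mu Z_X]=(1-2\gamma)^{|X|}$ and $\trace[\mu\,\sigma_I\sigma_{I'}^\dagger]=\delta_{II'}\gamma^{|I|}$.
Each set of size $r$ has $\binom rd$ subsets of size $r-d$, so
\begin{equation}
\trace[\mu W]=1-(1-2\gamma)^r+\sum_{d=1}^r\binom rd\gamma^d\leq2r\gamma+e^{r\gamma}-1<\tfrac18,
\end{equation}
using $r\gamma\leq1/25$.
The triangle inequality yields Eq.~(\ref{eqn:close}).

\subsection{Bounding the remaining term}

The vector $J^\dagger GJ\phi$ has weight $r$, and it is orthogonal to $\phi$ because $g$ has mean zero.
If it vanishes we are done.
Otherwise let $\chi$ be its normalisation, so that
\begin{equation}
\|J^\dagger GJ\phi\|=\sum_sg(s)\alpha(s),\qquad\alpha(s)=\mathrm{Re}\,\langle K_s\chi,K_s\phi\rangle .
\label{eqn:alpha}
\end{equation}
The unit vectors $\psi_\pm=(\phi\pm\chi)/\sqrt2$ satisfy $P_{\psi_+}-P_{\psi_-}=2\alpha$.
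Hence $\sum_s|\alpha(s)|\leq1/4$ by Eq.~(\ref{eqn:close}).

We also have $\alpha^2\leq P_\chi P_\phi$.
Thus $\alpha$ vanishes wherever $P_\phi$ does, and elsewhere
\begin{equation}
\frac{\alpha^2}{P_\phi}\leq|\alpha|+(P_\chi-P_\phi)_+ .
\end{equation}
Indeed, if $|\alpha|\leq P_\phi$ the left-hand side is at most $|\alpha|$, and if $|\alpha|>P_\phi$ it is at most $P_\chi<|\alpha|+P_\chi-P_\phi$.
Summing over the support of $P_\phi$ and using Eq.~(\ref{eqn:close}) again gives $\sum_s\alpha^2/P_\phi\leq1/2$.
The Cauchy--Schwarz inequality applied to Eq.~(\ref{eqn:alpha}) now shows that
\begin{equation}
\|J^\dagger GJ\phi\|^2\leq\tfrac12\var[g].
\end{equation}
Substituting this into Eq.~(\ref{eqn:split}) proves Eq.~(\ref{eqn:poincare}).

\section{Worst case error}
\label{sec:worst-case}

The rest of the argument is classical.
We split the loss into two stages, so that the detected photons form a small random subset of a larger sample, and apply Eq.~(\ref{eqn:poincare}) to the larger sample.
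Asking for an inequality to hold under pinnings is familiar from the theory of spectral independence~\cite{anari2020}, and polynomial approximation under non-product distributions has been studied in learning theory~\cite{chandrasekaran2026}.
We need no results from either.

Fix $\eta>0$ with $500k^2\eta\leq1$, and set
\begin{equation}
\gamma=\frac1{25k},\qquad\theta=\frac\eta\gamma\leq\frac1{20},\qquad\kappa=\sqrt{\frac{4k\theta}{1-\theta}}.
\end{equation}
These choices give
\begin{equation}
4\kappa^2=\frac{400k^2\eta}{1-\theta}\leq500k^2\eta\leq1 .
\label{eqn:kappa}
\end{equation}
Draw $(j_1,\dots,j_n)$ from $p_n$.
Independently, let $\Lambda\subseteq[n]$ contain each label independently with probability $\gamma$, and let $z_1,\dots,z_n$ be independent bits of mean $\theta$.
For $T\subseteq[n]$ write $u(T)=\sum_{\ell\in T}e_{j_\ell}$.
Then
\begin{equation}
S=u(\Lambda)\qquad\text{and}\qquad s=\sum_{\ell\in\Lambda}z_\ell\,e_{j_\ell}
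\end{equation}
are the outputs at transmissions $\gamma$ and $\eta$ respectively.
For a random variable $Y$ we write $\|Y\|^2=\mean[Y^2]$.

We will show that for every real function $h$ there is a polynomial $q$ of degree less than $k$ such that
\begin{equation}
\big\|\mean[h(S)\,|\,s]-q(s)\big\|\leq\left(500k^2\eta\right)^{k/2}\|h(S)\| .
\label{eqn:low-degree}
\end{equation}

\subsection{Expanding in the second stage of loss}

For a real function $f$ of Fock vectors, let $\Delta_jf(s)=f(s+e_j)-f(s)$ and $\Delta^u=\prod_j\Delta_j^{u_j}$.
Let $f_u(S')$ be the mean of $\Delta^uf(s')$, where $s'$ keeps each photon of $S'$ independently with probability $\theta$.
Conditioning on whether one extra photon is kept gives
\begin{equation}
f_u(S'+e_j)-f_u(S')=\theta f_{u+e_j}(S').
\label{eqn:derivative}
\end{equation}

Once the list and $\Lambda$ are fixed, $f(s)$ is a multilinear polynomial in the bits $z_\ell$.
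Its Taylor expansion about $z_\ell=\theta$, which is the usual biased Fourier expansion~\cite{odonnell2014}, reads
\begin{equation}
f(s)=\sum_{r\geq0}F_r[f],\qquad
F_r[f]=\sum_{\substack{T\subseteq\Lambda\\|T|=r}}f_{u(T)}\big(u(\Lambda\setminus T)\big)\prod_{\ell\in T}(z_\ell-\theta).
\label{eqn:levels}
\end{equation}
Products with different $T$ are orthogonal, and each has second moment $w^{|T|}$, where $w=\theta(1-\theta)$.
In particular, different levels $r$ are orthogonal.

Fix $T$, and condition on $T\subseteq\Lambda$ and $u(T)=u$.
By Sec.~\ref{sec:first-quantization}, $u(\Lambda\setminus T)$ then follows the distribution pinned at $u$ with transmission $\gamma$.
Let $\bar f_u$ be the mean of $f_u$ under that distribution.
Here and below we consider only those $u$ which occur with positive probability.
We split each level as
\begin{equation}
F_r[f]=A_r[f]+B_r[f],
\end{equation}
where $A_r[f]$ is obtained by replacing each coefficient in Eq.~(\ref{eqn:levels}) with its mean $\bar f_{u(T)}$.
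The coefficients of $B_r$ have conditional mean zero, so $A_r[f]$ is orthogonal to $B_r[f']$ for any two functions $f$ and $f'$.

For $r<k$ we have $r\gamma\leq1/25$, and Eq.~(\ref{eqn:poincare}) bounds the conditional variance of each coefficient.
Combining it with Eq.~(\ref{eqn:derivative}),
\begin{equation}
\|B_r[f]\|^2\leq4\theta^2w^r\,\mean\sum_{\substack{T\subseteq\Lambda\\|T|=r}}\ \sum_{\ell\in\Lambda\setminus T}f_{u(T\cup\{\ell\})}\big(u(\Lambda\setminus(T\cup\{\ell\}))\big)^2
=\frac{4(r+1)\theta^2}{w}\,\|F_{r+1}[f]\|^2,
\end{equation}
since each set of size $r+1$ appears $r+1$ times in the double sum.
Thus, for every $f$,
\begin{equation}
\|B_r[f]\|\leq\kappa\,\|F_{r+1}[f]\|\qquad(r<k).
\label{eqn:step}
\end{equation}

\subsection{Conditional expectations have low degree}

Suppose that $f(s)$ is orthogonal to every polynomial in $s$ of degree less than $k$, and write $y_r=\|F_r[f]\|$.
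We claim that
\begin{equation}
y_r\leq2\kappa\,y_{r+1}\qquad(r<k).
\label{eqn:chain}
\end{equation}
Equation~(\ref{eqn:step}) controls $B_r[f]$.
To control $A_r[f]$ we test $f$ against a suitable polynomial.

The polynomials of Eq.~(\ref{eqn:binomial-basis}) satisfy $\Delta^{u'}C_u=\delta_{uu'}$ whenever $|u'|\geq|u|$.
Fix $r<k$ and start from $Q=\sum_{|u|=r}\bar f_uC_u$.
This has $F_r[Q]=A_r[f]$, and all its higher levels vanish.
Then, for $r'=r-1,\dots,0$ in turn, subtract $\sum_{|u|=r'}\bar Q_uC_u$ from the current $Q$.
Each subtraction sets $A_{r'}[Q]$ to zero and leaves the levels above $r'$ unchanged.

The final $Q$ has degree at most $r$, and $F_{r'}[Q]=B_{r'}[Q]$ for all $r'<r$.
Repeated use of Eq.~(\ref{eqn:step}) gives $\|B_{r-d}[Q]\|\leq\kappa^d\|A_r[f]\|$ for $1\leq d\leq r$.
Because $f$ is orthogonal to $Q$,
\begin{equation}
\|A_r[f]\|^2=-\sum_{d=1}^r\mean\big[B_{r-d}[f]\,B_{r-d}[Q]\big]\leq\|A_r[f]\|\sum_{d=1}^r\kappa^{d+1}y_{r-d+1},
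\end{equation}
where we applied Eq.~(\ref{eqn:step}) to $B_{r-d}[f]$ as well.
Adding the bounds on $A_r[f]$ and $B_r[f]$, we find
\begin{equation}
y_r\leq\kappa\,y_{r+1}+\sum_{d=1}^r\kappa^{d+1}y_{r-d+1}.
\end{equation}
For $r=0$ the sum is empty and Eq.~(\ref{eqn:chain}) holds.
If it holds at all levels below $r$, then $y_{r-d+1}\leq(2\kappa)^{d-1}y_r$.
The sum is then at most $y_r\kappa^2/(1-2\kappa^2)$, which is at most $y_r/2$ by Eq.~(\ref{eqn:kappa}).
This proves Eq.~(\ref{eqn:chain}) by induction, and consequently
\begin{equation}
y_0\leq(2\kappa)^ky_k\leq(2\kappa)^k\|f(s)\| .
\end{equation}

Now let $q$ be the orthogonal projection of $\mean[h(S)|s]$ onto the polynomials of degree less than $k$.
Take $f(s)=\mean[h(S)|s]-q(s)$, extended arbitrarily to outcomes of probability zero.
Since $h(S)$ does not depend on the bits $z_\ell$, it is orthogonal to every level except $r=0$.
Therefore
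\begin{equation}
\|f(s)\|^2=\mean[f(s)h(S)]=\mean\big[F_0[f]\,h(S)\big]\leq(2\kappa)^k\|f(s)\|\,\|h(S)\| .
\end{equation}
Together with Eq.~(\ref{eqn:kappa}), this proves Eq.~(\ref{eqn:low-degree}).

\subsection{Error of the sampler}

We can now prove Eq.~(\ref{eqn:fixed-number}).
We may assume that $500k^2N\leq n$, as the bound otherwise exceeds one.
The step $t=0$ is exact, so fix $1\leq t<N$.
We apply Eq.~(\ref{eqn:low-degree}) at the auxiliary transmission $\eta=t/n$, and abbreviate $\zeta=(500k^2N/n)^{k/2}$.

Let $L_j$ be the number of labels $\ell\notin\Lambda$ with $j_\ell=j$.
By Eq.~(\ref{eqn:conditional}),
\begin{equation}
h_j(S):=\mean[L_j|S]=\frac{\|E_jE^S\ket\emptyset\|^2}{\|E^S\ket\emptyset\|^2}.
\end{equation}
Equation~(\ref{eqn:sum-rule}) gives $0\leq h_j\leq n\nu_j$, and $\mean[h_j]\leq np_1(j)=\nu_j$.
Hence $\|h_j(S)\|^2\leq n\nu_j^2$.

Given $S$, the variables $s$ and $L_j$ are independent, so $\mean[h_j(S)|s]=\mean[L_j|s]$.
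Each of the $n-|s|$ undetected labels lies outside $\Lambda$ with probability $(1-\gamma)/(1-\eta)$, and independently of this has mode $j$ with probability $\pi(j|s)$.
As $n-t=n(1-\eta)$, we obtain
\begin{equation}
\mean[h_j(S)|s]=n(1-\gamma)\,\pi(j|s)\qquad\text{when }|s|=t .
\end{equation}
The event $|s|=t$ has probability at least $1/(n+1)$, because $t$ is the most likely value of $\mathrm{Bin}(n,t/n)$.
Conditioned on it, $s$ has the distribution which defines $\mean_t$.
Dividing the polynomial in Eq.~(\ref{eqn:low-degree}) by $n(1-\gamma)$ gives a candidate for the minimisation (\ref{eqn:fit}), and so
\begin{equation}
\mean_t\left[\big(\pi(j|s)-q_{t,j}(s)\big)^2\right]\leq\frac{(n+1)\,\zeta^2\,n\nu_j^2}{n^2(1-\gamma)^2}\leq4\zeta^2\nu_j^2 .
\end{equation}
Taking square roots and using $\sum_j\nu_j=n$, the error $\epsilon_t(s)=\sum_j|\pi(j|s)-q_{t,j}(s)|$ satisfies $\mean_t[\epsilon_t]\leq2n\zeta$.

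Discarding negative values in Eq.~(\ref{eqn:sampler}) cannot increase the $\ell_1$ distance from $\pi(\cdot|s)$.
Normalising then moves the vector by $|1-\sum_jq_{t,j}(s)_+|\leq\epsilon_t(s)$.
Hence $\tv(\pi(\cdot|s),\hat\pi(\cdot|s))\leq\epsilon_t(s)$.
This also holds if the denominator vanishes, since then $\epsilon_t(s)\geq1$.

Finally, couple our sampler to the exact chain rule, using an optimal coupling at each step for as long as the two agree.
They both produce a given prefix of length $t$ with probability at most its probability under $p_t$.
They therefore first disagree at step $t$ with probability at most $\mean_t[\epsilon_t]$.
Summing over $t$ gives $\tv\leq2nN\zeta\leq n^2\zeta$, which is Eq.~(\ref{eqn:fixed-number}).

\section{Incorporating distinguishability}
\label{sec:distinguishability}

We now allow transmission $\eta$ and overlap $x$, using the mixture (\ref{eqn:mixture}) of Ref.~\cite{moylett2019}.
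We sample only part of that mixture.
First choose the set of photons which are kept and distinguishable, including each with probability $\eta(1-x)$.
Send each such photon $i$ to mode $j$ with probability $|U_{ji}|^2$.
This step is exact.

Each of the remaining $n'\leq n$ photons is now independently either lost, or kept and indistinguishable.
The latter has conditional probability
\begin{equation}
\xi=\frac{\eta x}{1-\eta+\eta x}.
\end{equation}
(If $\eta=1$ and $x=0$ no photons remain, and we set $\xi=0$.)
We draw $N$ from $\mathrm{Bin}(n',\xi)$, run the sampler of Sec.~\ref{sec:expansion} on these $n'$ inputs, and add the two Fock vectors.

There is no error when $N\leq k$.
For $N>k$, the bound $\binom Nk\geq(N/k)^k$ gives $N^k\leq e^kN(N-1)\cdots(N-k+1)$.
The mean of this falling factorial is at most $(n'\xi)^k$.
For each $n'\geq1$, Eq.~(\ref{eqn:fixed-number}) and Jensen's inequality thus bound the error by
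\begin{equation}
n^2(500k^2)^{k/2}\sqrt{\mean\left[(N/n')^k\,\mathbf 1_{N>k}\right]}\leq n^2\left(500e\,k^2\xi\right)^{k/2}.
\end{equation}
As $500e<1400$, averaging over the set of distinguishable photons proves Eq.~(\ref{eqn:main}).

\section{Comparison of runtimes}
\label{sec:comparison}

Two choices of $k$ show the reach of Eq.~(\ref{eqn:main}).
First, fix $\delta>0$ and $c\geq0$, and take $k=\lceil2(c+3)/\delta\rceil$.
If $\xi\leq n^{-\delta}$ the error is $O(n^{-c-1})$.
For all sufficiently large $n$, therefore,
\begin{equation}
\xi\leq n^{-\delta}\quad\Longrightarrow\quad\text{error at most }n^{-c}\text{ in time }m^{O(1+(c+1)/\delta)}.
\label{eqn:polynomial}
\end{equation}
Second, for any $0<\epsilon<1$ take $k=\lceil\log_2(n^2/\epsilon)\rceil$.
If $1400k^2\xi\leq1/4$ the error is at most $n^22^{-k}$, so
\begin{equation}
\xi\leq\frac1{5600\lceil\log_2(n^2/\epsilon)\rceil^2}\quad\Longrightarrow\quad\text{error at most }\epsilon\text{ in time }m^{O(1+\log(n/\epsilon))}.
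\label{eqn:quasi}
\end{equation}

\begin{table}[t]
\caption{\label{tab:comparison}Proved regimes for lossy Boson Sampling with indistinguishable single photons, at fixed total variation error. The last three rows also hold at inverse-polynomial error. Here $c_0>0$ is a sufficiently small constant.}
\begin{ruledtabular}
\begin{tabular}{llll}
Method & Interferometers & Mean surviving photons & Runtime\\
\hline
State truncation~\cite{moylett2019} & all & any & exponential in $\eta n$\\
Separable or thermal states~\cite{oszmaniec2018,garciapatron2019} & all & $c_0\sqrt n$ & polynomial\\
Low-degree truncation~\cite{go2026,lim2026,angrisani2026} & Haar-random & $\eta n$, any fixed $\eta<1$ & polynomial\\
Eq.~(\ref{eqn:polynomial}) & all & $n^{1-\delta}$, any fixed $\delta>0$ & polynomial\\
Eq.~(\ref{eqn:quasi}) & all & $c_0n/\log^2n$ & $m^{O(\log n)}$
\end{tabular}
\end{ruledtabular}
\end{table}

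Table~\ref{tab:comparison} sets these beside earlier results for $x=1$.
At $\eta=n^{-\delta}$ with $\delta<1/2$, state truncation takes time exponential in $n^{1-\delta}$ and the separable and thermal approximations give no guarantee, while Eq.~(\ref{eqn:polynomial}) gives polynomial time.
For Haar-random interferometers, Refs.~\cite{go2026,lim2026,angrisani2026} remain stronger than our bound.

Distinguishability can take the place of heavy loss.
We have $\xi\leq\eta x/(1-\eta)$, so at any fixed $\eta<1$ every interferometer can be simulated in polynomial time if $x\leq n^{-\delta}$, and in quasi-polynomial time if $x$ is below a small constant times $1/\log^2n$.
In both cases a constant fraction of the photons is detected.

These comparisons are asymptotic.
We have not optimised the constants, and Eq.~(\ref{eqn:main}) says nothing useful about the $50$ to $90$ photon devices considered in Ref.~\cite{moylett2019}.

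\section{Non-uniform loss and distinguishability}
\label{sec:non-uniform}

Our proof uses only the first $n$ columns of $U$, which may be any orthonormal vectors.
Other imperfections can therefore be absorbed into a larger interferometer.

Suppose photon $i$ has an arbitrary pure internal state $\varphi_i$, which we may take to be a unit vector in $\mathbb C^n$.
Resolve each output mode $j$ into $n$ internal modes $(j,v)$.
The matrix $V_{(j,v),i}=U_{ji}\varphi_i(v)$ has orthonormal columns, and describes the experiment as Boson Sampling with identical bosons in $mn$ modes.
Summing the counts over $v$ cannot increase the total variation distance.
Equation~(\ref{eqn:main}) thus holds for \emph{every} Gram matrix with $\xi$ replaced by $\eta$, at cost $(mn)^{O(k)}=m^{O(k)}$.
Independent mixed internal states are handled by first drawing a pure state for each photon.

For non-uniform loss we extract a layer of uniform loss, as in Refs.~\cite{oszmaniec2018,garciapatron2019,brod2020}.
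A passive lossy network is determined by its $m\times n$ transfer matrix $M$ from the occupied inputs to the detectors.
Let $\eta=\|M\|^2>0$ be the square of its largest singular value.
Then
\begin{equation}
V=\begin{pmatrix}M/\sqrt\eta\\ \sqrt{1-M^\dagger M/\eta}\end{pmatrix}
\end{equation}
has orthonormal columns.
Applying uniform transmission $\eta$, then $V$, and ignoring the last $n$ outputs reproduces the transfer matrix $M$.
Equation~(\ref{eqn:main}) therefore holds with this $\eta$.

In particular, consider a circuit of $D$ layers, each of which has transmission at most $\tau<1$ in every mode.
Whatever its connectivity, $\xi\leq\eta\leq\tau^D$.
By Eq.~(\ref{eqn:polynomial}), it can be simulated in polynomial time once $D\geq\delta\ln n/\ln(1/\tau)$ for any fixed $\delta>0$, where the square-root bounds require $\delta\geq1/2$.
By Eq.~(\ref{eqn:quasi}), inverse-polynomial error takes quasi-polynomial time once
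\begin{equation}
D\geq\frac{2\ln\ln n+O(1)}{\ln(1/\tau)}.
\end{equation}
For the same runtime and fixed $x$, the condition in Ref.~\cite{moylett2019} requires a depth of order $\log n$.

\section{Conclusion}
\label{sec:conclusion}

We have shown that no choice of interferometer keeps single-photon Boson Sampling hard, at inverse-polynomial error, when the transmission falls as any fixed power of $n$.
Quasi-polynomial simulation continues up to a transmission of order $1/\log^2n$.
The underlying reason is that lossy photon counts obey a Poincar\'e inequality whose constant is independent of the interferometer, and this forces the conditional probabilities to be close to low-degree polynomials.

The main open question is whether every interferometer can be simulated at a small \emph{constant} transmission.
Our argument loses one factor of $k$ through the condition $r\gamma\leq1/25$ and another in Eq.~(\ref{eqn:step}), and both would have to be removed.
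A second question concerns the lossless case.
There $\xi=1$ for every $x>0$, so our bound gains nothing from distinguishability alone.
It would also be of interest to prove a version of Eq.~(\ref{eqn:poincare}) for squeezed inputs, and to find out whether the sampler is accurate at small $k$ for devices of realistic size.

\end{document}
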